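\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[english]{babel}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\g{\gamma}
\def\l{\lambda}
\def\t{\theta}
\def\vol{\operatorname{vol}}

\newtheorem{Th}{Theorem}
\newtheorem*{ThF}{Theorem FT}
\newtheorem*{ThV}{Theorem VM}
\newtheorem{Pro}{Proposition}
\newtheorem*{de}{Definition}
\newtheorem*{Cor}{Corollary}

\begin{document}

\title[A polytope with no periodic thinnest covering]{A convex polytope in three-space with no periodic thinnest covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle {\small
\begin{quote}
\noindent{\bf Abstract.}
L.~Fejes T\'oth (1950) proved that a centrally symmetric convex disc has a lattice covering among its thinnest coverings by translates. It is an old problem whether lattices, or at least periodic sets, are optimal for every convex body.

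We show that this fails already in three-dimensional space. We construct a convex polytope in $\R^3$, find its translative covering density exactly, and prove that no thinnest covering by its translates is periodic, has finite local complexity, or is a finite union of translated lattices.
\end{quote}
}

\bigskip

Let $K$ be a convex body and $X$ a locally finite set in $\R^n$. We call $K+X$ a {\it covering} if the bodies $K+x$, $x\in X$, cover the space. Put
$$
 d(X)=\liminf_{R\to\infty}\frac{\#(X\cap[-R,R]^n)}{(2R)^n}.
$$
The {\it translative covering density} $\vartheta_T(K)$ is the infimum of $d(X)\vol K$ over all coverings, and a covering that attains it is {\it thinnest}. The minimum over lattices $X$ is denoted by $\vartheta_L(K)$. All lattices have full rank. A set $X$ is {\it periodic} if it is a finite union of translates of one lattice. It has {\it finite local complexity} if $X-X$ is locally finite. Periodic sets have this property, and so do the usual cut-and-project models of quasicrystals.

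Two classical theorems give cases in which lattices cannot be beaten.

\begin{ThF}[L.~Fejes T\'oth \cite{FT}, see also \cite{BR}]
If $K\subset\R^2$ is a centrally symmetric convex body, then $\vartheta_T(K)=\vartheta_L(K)$.
\end{ThF}

\begin{ThV}[B.A.~Venkov \cite{V}, P.~McMullen \cite{M}]
If translates of a convex body tile $\R^n$, then so do its translates along some lattice.
\end{ThV}

Theorem FT is conjectured to hold without symmetry. It does hold for triangles (J.~Januszewski \cite{J}) and for quarter-convex discs (K.~Sriamorn and F.~Xue \cite{SX}). For the problem of comparing lattice and translative arrangements of general convex bodies, see \cite[Ch.~1]{BMP} and \cite{Zo}. A weaker expectation, which for packings goes back to H.~Zassenhaus \cite{Z}, is that some optimal arrangement is always periodic.

The closest negative results either give up convexity or allow rotations. R.P.~Bambah, V.C.~Dumir and R.J.~Hans-Gill \cite{BDH} found a star domain with $\vartheta_T<\vartheta_L$. G.~Fejes T\'oth and W.~Kuperberg \cite{FK} beat all lattice coverings by using rotated copies of a convex body. Non-convex sets whose translates tile only non-periodically were constructed by R.~Greenfeld and T.~Tao \cite{GT} in high dimensions, and recently in dimension three \cite{O}. We know of no published example of a convex body in $\R^3$ with $\vartheta_T<\vartheta_L$.

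We prove that for coverings the weaker expectation is already false in $\R^3$.

\begin{Th}\label{T1}
There is a convex polytope $K\subset\R^3$ such that $\vartheta_T(K)=\frac14\vol K$, this density is attained, and for every thinnest covering $K+X$

{\rm(i)} $X$ does not have finite local complexity;

{\rm(ii)} $X$ is not a finite union of translates of lattices, even of different ones.

In particular, no thinnest covering is periodic, and $\vartheta_T(K)<\vartheta_L(K)$.
\end{Th}

If the planar conjecture is true, then three is the least possible dimension.

The polytope is a small perturbation of the rhombic dodecahedron. We reshape its eight trivalent vertices and its six four-valent vertices so that an optimal covering consists of rigid horizontal layers, and the shifts between consecutive layers obey a recurrence with no periodic solution. The idea of enforcing aperiodicity through a piecewise affine map without periodic orbits is due to J.~Kari \cite{Ka}. Our recurrence describes, in other coordinates, the orbits of the doubling map that stay in a semicircle. These were studied by S.~Bullett and P.~Sentenac \cite{BS}; we include a proof of the known fact that we need.

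Fix an irrational $\omega\in(0,1)$ and put
$$
 s=\sum_{j\ge1}\lfloor j\omega\rfloor2^{-j}\in(0,1),\qquad b=1-2s\in(-1,1).
$$

\begin{Pro}\label{P1}
The system
\begin{equation}\label{rec}
 |u_k-b|\le2,\qquad u_k=2u_{k-1}+b+\t_k,\qquad \t_k\in\{-4,4\}\qquad(k\in\Z)
\end{equation}
has a solution, but no periodic solution.
\end{Pro}

{\bf Proof}. Put $u_k=3+2s-4y_k$. The system becomes $y_k\in[s,s+1]$ and $y_{k+1}=2(y_k-t_k)$ with $t_k\in\{0,1\}$. Write $t_k=m_{k+1}-m_k$ with integers $m_k$. The only bounded solution of the recurrence for $y_k$ is
$$
 y_k=\sum_{j\ge1}(m_{k+j}-m_k)2^{-j}.
$$
For $m_k=\lfloor k\omega\rfloor$ we have $m_{k+j}-m_k-\lfloor j\omega\rfloor\in\{0,1\}$, so $y_k\in[s,s+1]$.

For a periodic solution, $m_k-k\beta$ is periodic for some rational $\beta$. If $\beta<\omega$, take $k$ at which this sequence is largest. Then $m_{k+j}-m_k\le\lfloor j\beta\rfloor$ for all $j\ge1$, and $y_k<s$. If $\beta>\omega$, take $k$ at which it is smallest. Then $m_{k+j}-m_k\ge\lceil j\beta\rceil$, and $y_k>s+1$. Both cases are impossible. \qed

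\bigskip

We now describe the polytope. From here on $|\cdot|$ is the maximum norm in $\R^3$. Let
\begin{gather*}
 \Lambda=\{\l\in\Z^3:\ \l_1\equiv\l_2\equiv\l_3\pmod2\},\\
 P=\{y\in\R^3:\ |y_1|\le1,\ |y_2|\le1,\ |y_1|+|y_2|+2|y_3|\le2\}.
\end{gather*}
Up to a linear map these are the face-centred cubic lattice and its Voronoi cell, the rhombic dodecahedron. Thus $P+\Lambda$ is a tiling, and $\vol P=4$. The trivalent vertices of $P$ are $(\xi,0,\eta/2)$ and $(0,\xi,\eta/2)$, where $\xi,\eta=\pm1$. The four-valent ones are
\begin{gather*}
 w_1=(1,1,0),\quad w_2=(-1,1,0),\quad w_3=(-1,-1,0),\quad w_4=(1,-1,0),\\
 w_5=(0,0,1),\quad w_6=(0,0,-1).
\end{gather*}
The {\it cell} of a vertex $h$ of the tiling is the convex hull of the points $\l\in\Lambda$ with $h\in P+\l$. A cell is either an octahedron with vertices $h+w_i$, or a tetrahedron with vertices $h-v$, where $v$ runs over $(\pm1,0,\eta/2)$, $(0,\pm1,-\eta/2)$ for one value of $\eta$. The cells tile the space, and each octahedron shares its faces with eight tetrahedra. The edges of the cells are translates of $(2,0,0)$, $(0,2,0)$ and $(\pm1,\pm1,1)$.

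For a small $\g>0$ we introduce the skew coordinates
$$
 [U,V,Z]=Up+Vq+(0,0,Z/4),\qquad p=(1,-\g,0),\quad q=(-\g,1,0).
$$
Put $I=[b-2,b+2]$ and $J=[b-4,b+4]$. To each trivalent vertex $v$ assign a segment $G_v$ and a vector $n_v$ orthogonal to all points of $G_v$:
$$
\begin{array}{lll}
 G_v=\eta Jq,& n_v=(\xi,\xi\g,\eta)&\text{for } v=(\xi,0,\eta/2),\\
 G_v=\eta Ip,& n_v=(\xi\g,\xi,\eta)&\text{for } v=(0,\xi,\eta/2).
\end{array}
$$
Next, let $H_i$ be the set of points $[U,V,Z]$ satisfying the following inequalities:
$$
\begin{array}{ll}
 H_1:& U+V\ge400;\\[2pt]
 H_2:& V\ge U,\quad V-5U\ge-200;\\[2pt]
 H_3:& U+V\le0;\\[2pt]
 H_4:& U-4V\ge-100,\quad U-6V\ge-300,\quad Z\le6U-3V;\\[2pt]
 H_5:& Z\ge\max\left\{\frac{4+b+V}8,\ \frac{V-U}2+\frac{4-b-V}8,\ \frac{V-U}2,\ \frac{U-V}2-50\right\};\\[4pt]
 H_6:& Z\le\min\{U,\ 350-U\}.
\end{array}
$$
To the vertex $v=-w_i$ assign the polytope $G_v=H_i\cap\{|U|,|V|,|Z|\le400\}$. Our body is
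$$
 K=\operatorname{conv}\bigcup_v\,(v+\e G_v),
$$
where the union is over all fourteen vertices of $P$.

We first fix a small $\g$ and then take $\e>0$ sufficiently small. The letters $c,C$ denote positive constants that may change from line to line. They may depend on $\g$, unless they are called absolute, but never on $\e$ or on the covering. For example, $(1-C\e)P\subset K\subset(1+C\e)P$.

We need two properties of the supporting planes of $K$. For $\g=0$, the edges of $P$ issuing from $-w_i$ have the directions $[\xi,0,\pm2]$, $[0,\eta,\pm2]$ if $w_i=(\xi,\eta,0)$, and $[\pm1,0,2\eta]$, $[0,\pm1,2\eta]$ if $w_i=(0,0,\eta)$. Write any of the linear inequalities defining $H_i$ as $g\ge\mathrm{const}$. By inspection, the linear form $g$ is positive on these four directions. So $-w_i$ is the only minimum point of $g$ on $P$, and this remains true for small $\g$. Hence, for small $\e$,
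\begin{equation}\label{sup4}
 K\subset-w_i+\e H_i,\qquad i=1,\dots,6.
\end{equation}
Similarly, for $\g=0$ the vector $n_v$ is a positive combination of the three outer facet normals at $v$. For instance,
\begin{equation}\label{nor}
 (1,0,1)=\tfrac12(1,0,0)+\tfrac14(1,1,2)+\tfrac14(1,-1,2).
\end{equation}
Hence there is an absolute $\kappa>0$ such that, for small $\g$ and $\e$,
\begin{equation}\label{sup3}
 \max_{y\in K}\langle n_v+m,y-v\rangle=\e\max_{y\in G_v}\langle m,y\rangle\qquad\text{if }\|m\|_1\le\kappa.
\end{equation}
The four vectors $n_v$ belonging to a tetrahedral cell sum to zero, and any three of them are independent. We take $\kappa$ so small that independence persists, uniformly, under such perturbations $m$.

Given numbers $u_k\in I$ and $\t_k\in[-4,4]$, define horizontal vectors $d_k$ and $s_k$ by
$$
 d_k=[u_k,\,b+\t_k,\,0],\qquad s_0=0,\qquad s_{k+1}-s_k=d_k.
$$
We call $\{\l+\e s_{\l_3}:\l\in\Lambda\}$ the {\it layered set} with parameters $u_k,\t_k$. It contains one translate of $2\Z^2$ at each integer height, so its density is $1/4$.

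\begin{Pro}\label{P2}
If the parameters of a layered set $X$ satisfy \eqref{rec}, then $K+X$ is a covering.
\end{Pro}

{\bf Proof}. Put $K_\l=K+\l+\e s_{\l_3}$. We shall triangulate the cells so that the four bodies at the vertices of each simplex have a common point.

Consider the tetrahedral cell of $h$ between the heights $k$ and $k+1$. If its lower edge is parallel to the first axis, then $h+\e s_k+\e(b+\t_k)q$ belongs to all four bodies. Otherwise $h+\e s_k+\e u_kp$ does.

Consider the octahedral cell of $h$ at height $k$, and label the vertex $h+w_i$ by $i$. Write points as $h+\e s_k+\e[U,V,Z]$, and put $t=u_{k-1}$, $\t=\t_k$. Within the range $|U|,|V|,|Z|\le350$, the six bodies contain the sets $H_1,\dots,H_4$, $H_5+d_k$, $H_6-d_{k-1}$ respectively. Since $u_k-b-\t=2t$, the last two sets are given by
\begin{equation}\label{caps}
\begin{aligned}
 Z&\ge\max\left\{\tfrac{4-\t+V}8,\ t+\tfrac{V-U}2+\tfrac{4+\t-V}8,\ t+\tfrac{V-U}2,\ \tfrac{U-V}2-t-50\right\},\\
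 Z&\le\min\{U+t,\ 350-U-t\}.
\end{aligned}
\end{equation}
By \eqref{rec}, $1\le t\le3$ if $\t=-4$, and $-3\le t\le-1$ if $\t=4$. Substitution verifies the following table.
$$
\begin{array}{c|c|c}
 \text{case}&\text{simplex}&\text{common point}\\ \hline
 \t=\pm4&1256&[100,\,300,\,100+t]\\
        &1456&[300,\,100,\,50-t]\\ \hline
 \t=-4  &2356&[0,\,0,\,t]\\
        &3456&[0,\,-1,\,t]\\ \hline
 \t=4   &2456&[4,\,4,\,1]\\
        &2345&[0,\,0,\,0]\\
        &2346&[0,\,0,\,-3]
\end{array}
$$
For $\t=-4$ these are the four simplices around the diagonal $56$. For $\t=4$ the bipyramid $2356\cup3456$ is divided instead into three simplices around the edge $24$, with no change on its boundary. In both cases we obtain a topological triangulation of the octahedron that keeps its eight faces.

The rest is the usual nerve argument. We have a triangulation of $\R^3$. Send the barycentre of each simplex, of any dimension, to a common point of the bodies at its vertices. Extend this linearly, in barycentric coordinates, over the barycentric subdivision, and call the resulting continuous map $F$. By convexity, $F$ maps each simplex of the subdivision into one of the bodies $K_\l$. Interpolate $s_k$ linearly between integers and put $\Psi(y)=y+\e s_{y_3}$. This is a homeomorphism of $\R^3$, and $F\circ\Psi^{-1}$ is at a bounded distance from the identity. By Brouwer's theorem $F$ is onto. \qed

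\bigskip

Let now $K+X$ be an arbitrary covering. We first examine it where it resembles $P+\Lambda$. Fix a small absolute constant $\delta>0$.

\begin{de}
A point $x\in X$ is regular if the points of $X$ at distance less than $20\frac12$ from $x$ can be listed as
$$
 x_\l=x+\l+a_\l,\qquad \l\in\Lambda,\ |\l|\le20,\qquad\text{with }|a_\l|\le\delta.
$$
Put $\rho(x)=\max_{|\l|\le10}|a_\l|$ for regular $x$, and $\rho(x)=\delta$ otherwise.
\end{de}

Clearly $a_0=0$. If $x$ and $x_\l$ are both regular, then $(x_\l)_\mu=x_{\l+\mu}$ whenever both sides are defined.

Let $x$ be regular. The {\it defect} of an edge $\l\mu$ of a cell is the distance from $a_\mu-a_\l$ to the set
$$
\begin{array}{ll}
 \e(Ip+Jq)&\text{if }\mu-\l=(\pm1,\pm1,1),\\
 \e(J-J)q&\text{if }\mu-\l=(2,0,0),\\
 \e(I-I)p&\text{if }\mu-\l=(0,2,0).
\end{array}
$$
For the tetrahedral cell of $h$ put $T_h=\sum_v\langle n_v,a_{h-v}\rangle$, the sum being over its four vertices $h-v$.

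The {\it octahedron of $x$} is the cell of $h=(-1,-1,0)$; its vertex number $1$ is $\l=0$. Let $\Delta$ be the largest defect of its twelve edges. Let $e$ be the first Cartesian coordinate of $a_0-a_{(0,-2,0)}$, and $f$ the second Cartesian coordinate of $a_0-a_{(-2,0,0)}$. Put
$$
 \sigma(x)=\Delta+|e|+|f|,\qquad \ell(x)=\frac14\sum T_h+2\g(e+f),
$$
where the sum is over the eight tetrahedra that share a face with the octahedron.

The quantity $\ell$ is a linear form in the field $(a_\l)$. For an affine field $a_\l=M\l+\mathrm{const}$ we have $T_h=-2\operatorname{tr}M-2\g(M_{12}+M_{21})$ and $e+f=2(M_{12}+M_{21})$. Therefore
\begin{equation}\label{aff}
 \ell=-4\operatorname{tr}M\qquad\text{for such a field.}
\end{equation}

\begin{Pro}\label{P3}
Let $K+X$ be a covering and $x\in X$ a regular point.

{\rm(a)} For a tetrahedral cell with $|h|\le15$, the defect of each of its edges is at most $T_h/\kappa$.

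{\rm(b)} $\ell(x)\ge c\,\sigma(x)$.

{\rm(c)} If $X$ is a layered set, then its parameters satisfy \eqref{rec}.
\end{Pro}

{\bf Proof}. For small $\delta$ and $\e$, a fixed neighbourhood of $x+h$ meets only the bodies $K+x_\l$ for which $\l$ is a vertex of the cell of $h$. These bodies must therefore cover it.

(a) Take two vertices $h-v$, $h-v'$ of the cell and a vector $m$ with $\|m\|_1\le\kappa$. Put $m_v=-m$, $m_{v'}=m$, and $m_w=0$ for the other two vertices $h-w$. By \eqref{sup3}, for each of the four vertices $h-w$ the corresponding body lies in the half-space
$$
 \langle n_w+m_w,\,y-x-h\rangle\le t_w,\qquad t_w=\langle n_w+m_w,a_{h-w}\rangle+\e\max_{z\in G_w}\langle m_w,z\rangle .
$$
The four normals sum to zero. So there is a point $y$ at which the four left-hand sides equal $t_w-\bar t$, where $\bar t$ is the mean of the $t_w$. This point is within $O(\delta+\e)$ of $x+h$, and it is uncovered if $\bar t<0$. Hence $\bar t\ge0$, which means
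$$
 T_h\ge\langle m,a_{h-v}-a_{h-v'}\rangle-\e\max_{z\in G_{v'}-G_v}\langle m,z\rangle .
$$
The maximum of the right-hand side over $m$ is $\kappa$ times the distance from $a_{h-v}-a_{h-v'}$ to $\e(G_{v'}-G_v)$. That distance is the defect of the edge.

(b) We claim that, with absolute constants,
\begin{equation}\label{ef}
 e+f\ge c(|e|+|f|)-C\Delta.
\end{equation}
Since $|e|+|f|\le C(\e+\Delta)$, this is clear for $\Delta\ge\e$. Let $\Delta<\e$ and $h=(-1,-1,0)$. Write
$$
 a_{h+w_i}=\e\alpha_i,\qquad \alpha_i=[U_i,V_i,Z_i].
$$
Then $\alpha_1=0$, and all $U_i,V_i,Z_i$ are at most $20$ in absolute value. By \eqref{sup4}, the six closed sets $H_i'=H_i+\alpha_i$ cover the box $|U|,|V|,|Z|\le400$. Put
$$
 t=\frac{U_5-V_5}2,\qquad r=\frac{5U_2-V_2}6,\qquad r_j=\frac{U_4-jV_4}{1+j}\quad(j=4,6).
$$

The vertical line $U=100+r$, $V=300-r$ misses $H_3'$ and $H_4'$. After an arbitrarily small decrease of $V$ it also misses $H_1'$ and $H_2'$. So its part inside the box is covered by $H_5'\cup H_6'$. On this line
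$$
 Z\ge100-r+t+Z_5\ \text{ in }H_5',\qquad Z\le100+r-U_6+Z_6\ \text{ in }H_6'.
$$
Likewise, the line $U=300+r_j$, $V=100-r_j$ misses $H_2'$ and $H_3'$. After an arbitrarily small decrease of $U$ it also misses $H_1'$ and $H_4'$. On this line
$$
 Z\ge50+r_j-t+Z_5\ \text{ in }H_5',\qquad Z\le50-r_j+U_6+Z_6\ \text{ in }H_6'.
$$
Neither line can have a gap, so
\begin{equation}\label{two}
 t+U_6+Z_5-Z_6\le2r,\qquad -t-U_6+Z_5-Z_6\le-2r_j .
\end{equation}
Adding gives $r-r_j\ge Z_5-Z_6$. By the definition of the defects,
$$
 \e\alpha_2=[0,-f,0]+O(\Delta),\quad \e\alpha_4=[-e,0,0]+O(\Delta),\quad \e Z_5,\ \e Z_6=O(\Delta).
$$
Taking $j=4$ and $j=6$ we get $6e+5f\ge-C\Delta$ and $6e+7f\ge-C\Delta$. Consequently
$$
 |6e+5f|+|6e+7f|\le12(e+f)+4C\Delta,
$$
which proves \eqref{ef}.

By (a), each of the eight numbers $T_h$ in $\ell(x)$ is nonnegative, and one of them is at least $\kappa\Delta$. Thus
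$$
 \ell(x)\ge(\kappa/4-2\g C)\Delta+2\g c(|e|+|f|),
$$
with the absolute constants of \eqref{ef}. For small $\g$ this gives (b).

(c) All points of a layered set are regular. Take $x$ at height $k$. Then $\Delta=0$, $\alpha_1=\dots=\alpha_4=0$, $\alpha_5=d_k$ and $\alpha_6=-d_{k-1}$. So \eqref{two} gives $t=u_{k-1}$, that is, $u_k=2u_{k-1}+b+\t_k$. Hence $H_5'$ and $H_6'$ are given by \eqref{caps} with $\t=\t_k$.

Suppose that $|\t|<4$. Then we can choose $Z$ with
$$
 \max\{0,\,t\}<Z<\max\left\{\frac{4-\t}8,\ t+\frac{4+\t}8\right\}.
$$
The point $[0,0,Z]$ lies outside $H_1'$, $H_4'$, $H_5'$ and $H_6'$. For small $U>0$ the point $[U,0,Z]$ also lies outside $H_2'$ and $H_3'$, so it is uncovered. Therefore $|\t|=4$. \qed

\bigskip

Points at which $X$ is far from $\Lambda$ will be paid for by overlaps. Let $N(y)$ be the number of bodies $K+x$, $x\in X$, that contain $y$.

\begin{Pro}\label{P4}
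There are constants $C_0$ and $R_0\ge2$ such that, for every covering $K+X$ and every $x\in X$ with $\rho(x)\ge C_0\e$,
$$
 \int_{|y-x|\le R_0}(N(y)-1)\,dy\ge c\,\rho(x).
$$
\end{Pro}

{\bf Proof}. Let $x$ be regular. For a tetrahedral cell let $r$ be the largest of the numbers $|a_\l-a_\mu|$ over its edges. Some such cell with $|h|\le15$ has $r\ge c\rho(x)$. By Proposition \ref{P3}(a), $T_h\ge\kappa r-C\e$. Replacing the $n_v$ by their values at $\g=0$ changes $T_h$ by at most $2\g r\le\kappa r/2$.

By \eqref{nor}, the changed sum is a combination, with coefficients $1/2$ and $1/4$, of the six numbers $\langle\nu,a_\l-a_\mu\rangle$. Here $\l\mu$ is an edge of the cell, and $\nu$ is the outer normal of $P+\l$ on its common facet with $P+\mu$. One of these numbers is therefore at least $cr-C\e$. Since $K\supset(1-C\e)P$, the bodies $K+x_\l$ and $K+x_\mu$ overlap near the centre of that facet in a plate of area at least $c$ and thickness at least $cr-C\e$. For large $C_0$ this proves the assertion at regular points.

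For the other points we use the fact that $\Lambda$ is the only set containing $0$ along which $P$ tiles. To see this, pass to the coordinates in which all dihedral angles of $P$ equal $120^\circ$. Around a generic point of an edge of a tile, the full angle is a sum of terms $120^\circ$ and $180^\circ$ with at least one term $120^\circ$. So there is no term $180^\circ$, and no edge runs through the relative interior of a facet of another tile. Opposite facets of $P$ are translates of each other. Hence facets of adjacent tiles that overlap must coincide, and the tiling is $P+\Lambda$.

Suppose the assertion fails at irregular points for arbitrarily small $\e$. Then there are $\e_j\to0$ and coverings, by the corresponding bodies along sets $X_j$, such that $0$ is an irregular point of $X_j$ and $\int_{|y|\le j}(N_j-1)\to0$. On each compact set the $X_j$ are eventually $\frac14$-separated. So a subsequence converges locally to a set along which $P$ tiles. This set is $\Lambda$, and $0$ is regular in $X_j$ for some $j$, a contradiction. \qed

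\medskip

We can now find the covering density and describe the optimal coverings. The proof is an estimate of Peierls type: the irregular part of a covering costs more than can be gained along its boundary.

\begin{Th}\label{T2}
Every covering $K+X$ has $d(X)\ge1/4$. If $d(X)=1/4$, then some sequence of translates of $X$ converges locally to a layered set whose parameters satisfy \eqref{rec}.
\end{Th}

{\bf Proof}. Let $Y=X\cap[-R,R]^3$ and $\tau_0=C_0\e$. Take a threshold $\tau\in[\tau_0,\tau_*]$, where $\tau_*<\delta$ is a small constant. The constants $c,C$ below do not depend on $\tau$ or $R$. Put
$$
 A=\{x\in Y:\rho(x)\le\tau\},\qquad B=Y\setminus A,\qquad E=\tau\,\#B+R^2.
$$
Call $x\in A$ {\it interior} if all points of $X$ within distance $15$ of $x$ belong to $A$. The points of $A$ are $\frac12$-separated, so at most $C(\#B+R^2)$ of them are not interior. Thus errors of size $O(\tau)$ at all the non-interior points add up to at most $CE$.

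{\it The volume occupied by $A$.} Cut each octahedral cell into four simplices around its diagonal $13$. For $x\in A$, interpolate the $a_\l$ affinely on the resulting triangulation. This gives a map $a$ on $[-8,8]^3$ with $|a|+|\nabla a|\le C\tau$. Put
$$
 \Phi_x(y)=x+y+a(y),\qquad P_x=\Phi_x(P),\qquad \Omega=\bigcup_{x\in A}P_x .
$$
For small $\tau_*$ the map $\Phi_x$ is injective, and
\begin{equation}\label{close}
 x+(1-C\tau)P\subset P_x\subset x+(1+C\tau)P .
\end{equation}
If $x$ is interior, then $\Phi_x(P+\l)=P_{x_\l}$ for $|\l|\le5$, and so $K+x\subset\Omega$.

Every term of $\det(\mathrm{Id}+M)-1-\operatorname{tr}M$ has degree at least two and contains an entry of one of the first two columns of $M$. Every simplex of our triangulation has two independent horizontal edges. The increments of $a$ along the edges from $\l$ to $\l-(2,0,0)$ and to $\l-(0,2,0)$ are at most $C\sigma(x_\l)$. Hence, for interior $x$,
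\begin{equation}\label{vol}
 \vol P_x\le4+\ell'(x)+C\tau\sum_{|\l|\le3}\sigma(x_\l),\qquad \ell'(x)=\int_P\operatorname{div}a .
\end{equation}

By \eqref{aff}, $\ell+\ell'$ is a fixed linear form in $(a_\l)_{|\l|\le5}$ that vanishes on affine fields. Let $\mu$ run over the basis $(2,0,0)$, $(0,2,0)$, $(1,1,1)$ of $\Lambda$. Since the form vanishes on constant fields, it can be written as
$$
 \ell+\ell'=\sum_\mu\sum_{|\l|\le5}\langle c_{\l,\mu},\,a_{\l+\mu}-a_\l\rangle .
$$
Since it vanishes on linear fields, $\sum_\l c_{\l,\mu}=0$ for each $\mu$. For $x\in A$ put $g_\mu(x)=x_\mu-x-\mu$, so that $|g_\mu(x)|\le\tau$. At an interior point, $a_{\l+\mu}-a_\l=g_\mu(x_\l)$, and $x\mapsto x_\l$ maps the interior points injectively into $A$. So the sum of $a_{\l+\mu}-a_\l$ over all interior points differs from $\sum_Ag_\mu$ by at most $CE$. It follows that the sum of $\ell+\ell'$ over the interior points is at most $CE$.

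Now sum \eqref{vol} and use Proposition \ref{P3}(b). At non-interior points use \eqref{close} and $\sigma\le C\tau$. For small $\tau_*$ the last term of \eqref{vol} is absorbed, and we get
\begin{equation}\label{good}
 \vol\Omega\le4\,\#A-c\sum_A\sigma+CE .
\end{equation}

{\it The remaining volume.} Let $N_Y(y)$ count the bodies $K+x$, $x\in Y$, that contain $y$, and let $W$ be the closed $R_0$-neighbourhood of $B$. We claim that
\begin{equation}\label{exc}
 \int_W(N_Y-1)_+\ge c\sum_B\rho-CR^2 .
\end{equation}
Divide the space into unit cubes. If a cube contains $n\ge100$ points of $B$, their bodies lie in $W$ and in a cube of volume $64$. So they produce an overlap of at least $3n-64\ge n$. To the points of $B$ in the other cubes apply Proposition \ref{P4}, omitting the $O(R^2)$ of them that lie within $R_0+2$ of the boundary of $[-R,R]^3$. Each point of $W$ is used a bounded number of times, which proves \eqref{exc}.

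For $x\in A$, the function $(N_Y-1)_+$ is bounded on $P_x$, and by \eqref{close} it vanishes there outside a set of volume $C\tau$. At most $C\,\#B$ of the sets $P_x$ meet $W$. Thus $W\cap\Omega$ contributes at most $CE$ to the integral in \eqref{exc}. Further, $\vol((K+x)\setminus\Omega)$ is zero for interior $x$ and at most $C\tau$ for the other $x\in A$. Finally, $\vol K\le4+C\tau$. Therefore
$$
 \vol\bigl((K+Y)\setminus\Omega\bigr)=\int_{\R^3\setminus\Omega}\bigl(N_Y-(N_Y-1)_+\bigr)\le4\,\#B-c\sum_B\rho+CE .
$$
The set $K+Y$ contains $[-R+2,R-2]^3$. Put $D=4\,\#Y-(2R)^3$. Adding \eqref{good}, we obtain
\begin{equation}\label{main}
 D\ge c\sum_A\sigma+c\sum_B\rho-CE .
\end{equation}

{\it The choice of the threshold.} The increment of $a$ along an edge is at most $C\e$ plus the defect of that edge. So, for interior $x$,
$$
 \rho(x)\le C_1\e+C\sum_{|\l|\le12}\sigma(x_\l),
$$
with an absolute $C_1$. We may assume that $C_0\ge2C_1$. Then the sum of $\rho$ over the points of $A$ with $\rho>\tau_0$ is at most $C\sum_A\sigma+CE$. Put
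$$
 S=\sum_{x\in Y,\ \rho(x)>\tau_0}\rho(x),\qquad S'=\sum_{x\in Y,\ \rho(x)\le\tau_0}\sigma(x).
$$
Inequality \eqref{main} now gives, for every $\tau\in[\tau_0,\tau_*]$,
$$
 D\ge c_2(S+S')-C_2\,\tau\,\#\{x\in Y:\rho(x)>\tau\}-C_2R^2 ,
$$
with $c_2,C_2$ independent of $\e$. Fix an integer $L\ge4C_2/c_2$, and take $\e$ so small that $2^L\tau_0\le\tau_*$. For the thresholds $\tau_j=2^j\tau_0$ we have
$$
 \sum_{j=0}^{L-1}\tau_j\,\#\{x\in Y:\rho(x)>\tau_j\}\le2S .
$$
So one of the terms is at most $2S/L$. Using that threshold, we arrive at
\begin{equation}\label{fin}
 4\,\#Y-(2R)^3\ge\tfrac12c_2(S+S')-C_2R^2 .
\end{equation}
In particular, $d(X)\ge1/4$.

{\it The case of equality.} Let $d(X)=1/4$. By \eqref{fin}, $S+S'=o(R^3)$ along a sequence $R\to\infty$. For a fixed $j$, only $o(R^3)$ points of $Y$ violate one of the conditions $\rho\le\tau_0$, $\sigma\le1/j$. The other points are separated, and there are at least $cR^3$ of them. Hence there is $z_j\in X$ such that both conditions hold at all points of $X$ within distance $j$ of $z_j$.

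A subsequence of $X-z_j$ converges locally to a set $X'\ni0$. Then $K+X'$ is a covering, and every point of $X'$ is regular and has $\sigma=0$. So $X'$ is invariant under $2\Z^2\times\{0\}$, and
$$
 x_{(1,1,1)}-x\in(1,1,1)+\e(Ip+Jq)\qquad\text{for all }x\in X'.
$$
The repeated steps $x\mapsto x_{\pm(1,1,1)}$ from $0$ therefore produce a layered subset of $X'$. By regularity $X'$ has no other points. Its parameters satisfy \eqref{rec} by Proposition \ref{P3}(c). \qed

\medskip

{\bf Proof of Theorem \ref{T1}}. Propositions \ref{P1} and \ref{P2} give a covering with $d(X)=1/4$, and by Theorem \ref{T2} it is thinnest. Let $K+X$ be any thinnest covering, and let $X'$ be the layered set given by Theorem \ref{T2}.

(i) Suppose that $X-X$ is locally finite. It is then closed, so it contains $X'-X'$, and hence all the vectors $(1,1,1)+\e d_k$. Thus $u_k$ takes finitely many values, and $u_i=u_j$ for some $i<j$. Conditions \eqref{rec} relate only consecutive terms. So repeating the block $u_i,\dots,u_{j-1}$ gives a periodic solution, contrary to Proposition \ref{P1}.

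(ii) Suppose that $X$ is a finite union of translates of lattices $\Gamma_j$. The tori $\R^3/\Gamma_j$ are compact, so the same is true of $X'$. All points of $X'$ have integer heights. Hence there is an integer $m\ge1$ such that every $\Gamma_j$ contains a vector of height $m$. Through each point of $X'$ there then passes a two-sided arithmetic progression in $X'$ whose step has height $m$.

Thus, for each $k$, the sequence $\e s_{k+nm}$, $n\in\Z$, is an arithmetic progression modulo $2\Z^2$, and so is $\e d_{k+nm}$. The second differences of the latter sequence lie in $2\Z^2$ and are $O(\e)$, so they vanish. Being bounded, the sequence is constant. Therefore $u_{k+m}=u_k$ for all $k$, again contrary to Proposition \ref{P1}. \qed

\medskip

Since Theorem \ref{T1} excludes finite local complexity, and not only periodicity, it passes to prisms.

\begin{Cor}
For every $n\ge3$, the convex polytope $K\times[0,1]^{n-3}$ has no periodic thinnest covering.
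\end{Cor}

{\bf Proof}. The product of a set from Proposition \ref{P2} with $\Z^{n-3}$ gives a covering with $d=1/4$. Suppose that a set $X$ with period lattice $\Gamma$ and $d(X)\le1/4$ gives a covering. For $z\in\R^n/\Gamma$, let $X_z$ be the projection to $\R^3$ of $(X+z)\cap(\R^3\times[-1,0]^{n-3})$. Then $K+X_z$ covers $\R^3$. The set $X_z-X_z$ lies in the projection of $(X-X)\cap(\R^3\times[-1,1]^{n-3})$, so it is locally finite.

The mean over $z$ of $\#(X_z\cap[-R,R]^3)$ is at most $d(X)(2R)^3$. By Fatou's lemma, $d(X_z)\le1/4$ for some $z$. This contradicts Theorem \ref{T1}(i). \qed

\medskip

{\bf Remark}. We do not treat coverings by centrally symmetric bodies, the planar conjecture, or the corresponding question for packings in $\R^3$.

\end{document}
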